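# Unconditional uniqueness and regularity for the 2D nonhomogeneous MHD system with vacuum and finite-energy data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonhomogeneous incompressible MHD system in a smooth bounded planar domain, with constant viscosity and any positive continuous density-dependent resistivity. We prove that every finite-energy datum with bounded nonnegative density generates exactly one weak solution in the energy class. This solution is strong for positive times and satisfies the energy equality. No energy inequality is assumed, and there is no condition on the vacuum set. For zero magnetic field, this proves uniqueness of Lions' weak solutions of the constant-viscosity inhomogeneous Navier–Stokes equations in such domains, with arbitrary vacuum.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded connected smooth domain and let $\eta:[0,\infty)\to(0,\infty)$ be continuous. Write $\nabla^\perp=(-\partial_2,\partial_1)$ and $u\times B=u_1B_2-u_2B_1$. We study

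$$
\begin{cases}
\rho_t+\operatorname{div}(\rho u)=0,\qquad \operatorname{div}u=\operatorname{div}B=0,\\
(\rho u)_t+\operatorname{div}(\rho u\otimes u)-\Delta u+\nabla P=\operatorname{div}(B\otimes B),\\
B_t=\nabla^\perp\big(\eta(\rho)\operatorname{curl}B-u\times B\big),\\
u=0,\quad B\cdot n=0,\quad \eta(\rho)\operatorname{curl}B=0\quad\text{on }\partial\Omega .
\end{cases}\tag{1.1}
$$

For $\eta\equiv1$ this is the problem of Huang and Wang [HW]. We assume only

$$
0\le\rho_0\in L^\infty,\qquad \sqrt{\rho_0}\,u_0\in L^2,\qquad B_0\in L^2,\quad \operatorname{div}B_0=0,\quad B_0\cdot n=0.\tag{1.2}
$$

Let $V=\{v\in H^1_0(\Omega)^2:\operatorname{div}v=0\}$. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm and $\|\cdot\|=\|\cdot\|_2$.

**Definition.** A *weak solution* on $[0,T]$ is a triple with

$$
0\le\rho\in L^\infty_{t,x},\qquad u\in L^2_tV,\qquad \sqrt\rho\,u\in L^\infty_tL^2,\qquad B\in L^\infty_tL^2\cap L^2_tH^1,
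$$

with $\operatorname{div}B=0$ and $B\cdot n=0$, such that

$$
\begin{aligned}
\tfrac{d}{dt}\textstyle\int\rho\zeta&=\textstyle\int\rho u\cdot\nabla\zeta,\\
\tfrac{d}{dt}\textstyle\int\rho u\cdot\varphi&=\textstyle\int(\rho u\otimes u-\nabla u-B\otimes B):\nabla\varphi,\\
\tfrac{d}{dt}\textstyle\int B\cdot\psi&=-\textstyle\int(\eta(\rho)\operatorname{curl}B-u\times B)\operatorname{curl}\psi .
\end{aligned}
$$

Here $\zeta\in C^\infty(\overline\Omega)$, $\varphi\in V$, and $\psi\in C^\infty(\overline\Omega)^2$ is divergence-free and tangent to $\partial\Omega$. The identities are understood in time-integrated form, with initial values $\int\rho_0\zeta$, $\int\rho_0u_0\cdot\varphi$ and $\int B_0\cdot\psi$.

This formulation sees $u_0$ only through the $L^2$-orthogonal projection $k_0$ of $\sqrt{\rho_0}u_0$ onto the closure of $\sqrt{\rho_0}\,V$. If $u_0\in L^2$ is divergence-free and tangent to the boundary, then $k_0=\sqrt{\rho_0}u_0$.

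**Theorem.** *Assume (1.2).*

1. *For every $T>0$, problem (1.1) has exactly one weak solution on $[0,T]$. Hence it has a unique global weak solution.*

2. *The solution is strong for $t>0$. On compact subintervals of $(0,\infty)$, and for all $p<\infty$,*
$$
u\in L^\infty_tH^2\cap L^2_tW^{2,p},\quad u_t\in L^2_tH^1,\quad \sqrt\rho\,u_t,\ \nabla P,\ B_t\in L^\infty_tL^2,
$$
$$
B\in L^\infty_tW^{1,p},\qquad \eta(\rho)\operatorname{curl}B\in L^\infty_tH^1_0 .
$$

3. *The functions $\sqrt\rho\,u$ and $B$ belong to $C([0,\infty);L^2)$, with initial values $k_0$ and $B_0$, and*
$$
\|\sqrt\rho\,u(t)\|^2+\|B(t)\|^2+2\int_0^t\!\!\int\big(|\nabla u|^2+\eta(\rho)|\operatorname{curl}B|^2\big)=\|k_0\|^2+\|B_0\|^2 .\tag{1.3}
$$

4. *If $u_0\in V$ and $B_0\in H^1$, then $u,B\in L^\infty(0,T;H^1)$ and $u\in L^1(0,T;W^{2,4})$ for every $T$. In that case $W^{1,p}$ or $H^2$ regularity of $\rho_0$ persists.*

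### Previous results

Finite-energy weak solutions exist by Lions [Li] for Navier–Stokes, and by Gerbeau and Le Bris [GL] for MHD with density-dependent conductivity.

Huang and Wang [HW] constructed a unique global strong solution of (1.1) when $\eta$ is constant, $(\rho_0,u_0,B_0)\in H^2$, and a compatibility condition holds. Later MHD results include strong solutions in the whole plane [LXZ], strong solutions with variable viscosity and small $\nabla\mu(\rho_0)$ [Zh], and Fujita–Kato solutions with discontinuous density [LNS].

The strongest uniqueness results for large rough data that I know concern $B=0$:

| Reference | Domain | Density | Velocity |
|---|---|---|---|
| Danchin–Mucha [DM] | bounded, or torus | bounded, nonnegative | $H^1$ |
| Hao–Shao–Wei–Zhang [HSWZ1], Škondrić [Sk] | $\mathbb R^2$ | bounded, and bounded away from $0$ | $L^2$ |
| Škondrić–Violini [SV] | $\mathbb R^2$ | indicator of a Lipschitz domain | $\dot B^0_{2,1}$ |
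| Violini [Vi], among "immediately strong" solutions | $\mathbb R^2$ | indicator of a Lipschitz domain | $L^2$ |
| H. Wang [Wa] | bounded | bounded, and bounded away from $0$ | $L^2$ |

The paper [Wa] (November 2026) also constructs solutions with vacuum that are strong for $t>0$. It records uniqueness for general densities with vacuum as a longstanding open problem.

### What is new

- Uniqueness holds at the energy level for **every** bounded nonnegative density. This is new already for $B=0$, where it solves the problem left open in [Wa].
- Uniqueness holds in the **whole energy class**. Regularity and the energy equality are conclusions.
- The resistivity $\eta(\rho)$ may be **discontinuous in space, with arbitrarily large contrast**.

Variable viscosity and unbounded domains are not treated.

### Method

At the energy level one cannot expect $\nabla u\in L^1_tL^\infty$, and in vacuum the kinetic energy does not control $\|u\|$. We compare two solutions through their relative flow $\Phi$, which we control only in $H^1$. This is enough because in two dimensions the adjugate of $\nabla\Phi$ is linear in $\nabla\Phi$, and the pressure errors are Jacobians.

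Several ideas are borrowed. Time-weighted estimates for material derivatives, and comparison along particle paths, go back to Hoff [Ho1, Ho2]. Lagrangian uniqueness with a divergence corrector is used in [DM]. The div–curl treatment of the pressure follows [De, LSZ]. Lemma 2.2 is a variant of estimates in [HSWZ2, Wa], and the duality bound (5.1) is of the kind used in [HSWZ1].

## 2. Preliminaries

We set $(\nabla u)_{ij}=\partial_ju_i$ and $\dot f=D_tf=f_t+u\cdot\nabla f$. Repeated indices are summed, and pressures have mean zero. For a $2\times2$ matrix, $\operatorname{adj}M=(\operatorname{tr}M)I-M$. For vector fields define

$$
J(\xi,v)=\operatorname{tr}(\nabla v\operatorname{adj}\nabla\xi)=\nabla^\perp\xi_1\cdot\nabla v_2+\nabla^\perp v_1\cdot\nabla\xi_2 .
$$

We use the Poincaré inequality, Ladyzhenskaya's inequality $\|f\|_4^2\lesssim\|f\|\|f\|_{H^1}$, and $\|f\|_\infty^2\lesssim\|f\|_4\|f\|_{W^{1,4}}$ without comment.

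**Transport** [DL, Li]. For $u\in L^2_tV$, bounded solutions of $r_t+\operatorname{div}(ru)=0$ are unique, renormalized, and continuous in time with values in $L^p$, $p<\infty$. They converge in $C_tL^p$ if the data converge boundedly a.e. and the velocities converge in $L^1_{t,x}$ while staying bounded in $L^2_tV$. By density,

$$
\frac d{dt}\int r\zeta=\int rD_t\zeta\qquad\text{for }\zeta\in W^{1,1}_tL^1\cap L^2_tW^{1,4/3}.\tag{2.1}
$$

In particular $\sigma=1/\eta(\rho)$ is transported and lies between two positive constants.

**The flux function.** Write $B=\nabla^\perp A$, where $A$ is constant on each boundary component and zero on the outer one. Then $\operatorname{curl}B=\Delta A$ and $u\times B=u\cdot\nabla A$. Let $A_*$ be the harmonic function with the boundary values of $A$.

Test the induction equation with $\psi=\nabla^\perp\chi$. Taking $\chi$ harmonic and locally constant on $\partial\Omega$ shows that $A_*$ is independent of time. Taking $\chi$ zero on $\partial\Omega$, with $\Delta\chi$ arbitrary, gives

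$$
\sigma E=\Delta A,\qquad E:=D_tA,\qquad A-A_*\in L^\infty_tH^1_0\cap L^2_tH^2,\qquad A(0)=A_0.\tag{2.2}
$$

Conversely, (2.2) implies the weak induction equation. Since $A_*$ lies in a finite-dimensional space of smooth functions, each of its norms is bounded by $C\|B_0\|$.

**Stokes estimates** [Ga, Chapter IV]. We use three standard facts.

- **(S1)** If $-\Delta v+\nabla p=G$, $\operatorname{div}v=0$ and $v|_{\partial\Omega}=0$, then $\|v\|_{W^{2,r}}+\|p\|_{W^{1,r}}\lesssim\|G\|_r$ for $1<r<\infty$.
- **(S2)** For $f\in L^2$ of mean zero, the problem $-\Delta Z+\nabla q=0$, $\operatorname{div}Z=f$, $Z\in H^1_0$ has a unique solution, and $\|\nabla Z\|+\|q\|\lesssim\|f\|$.
- **(S3)** There is $\ell_0(\Omega)>0$ with the following property. Let $x\in\overline\Omega$, $\ell\le\ell_0$ and $\Omega_\ell=\{y\in\Omega:|y-x|<\ell\}$. If $v\in V$ and $-\Delta v+\nabla p=0$ in $\Omega_{8\ell}$, then
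$$\sup_{\Omega_\ell}|\nabla v|+\operatorname{osc}_{\Omega_\ell}p\le C(\Omega)\,\ell^{-1}\|\nabla v\|_{L^2(\Omega_{8\ell})}.$$

Fact (S3) is local interior and boundary regularity, applied to the rescaled domains, which are uniformly smooth.

**Lemma 2.1.** *Let $b\in L^2$ be divergence-free in $\Omega$. Let $\psi\in H^1\cap L^\infty$ and $\chi\in H^1$, with at least one of them in $H^1_0$. Then*

$$
\Big|\int\psi\,b\cdot\nabla\chi\Big|\lesssim\|\nabla\psi\|\|b\|\|\nabla\chi\|.\tag{2.3}
$$

*Consequently, for $\xi,\varphi\in H^1_0$, $u\in V$, $v\in V\cap H^2$ and $p\in H^1$,*

$$
\Big|\int\psi J(\xi,\varphi)\Big|\lesssim\|\nabla\psi\|\|\nabla\xi\|\|\nabla\varphi\|,\tag{2.4}
$$

$$
\Big|\int(u\cdot\nabla v)\cdot(-\Delta v+\nabla p)\Big|\lesssim\|\nabla u\|\|\nabla v\|\,\|-\Delta v+\nabla p\|.\tag{2.5}
$$

*Proof.* On $\mathbb R^2$ with $b=\nabla^\perp\beta$, (2.3) is Wente's inequality; see [CLMS]. In $\Omega$, write $b=\nabla^\perp\beta+b_0$, where $b_0$ is a combination of the fields $(x-x_i)/|x-x_i|^2$, with one point $x_i$ in each hole. Then $\|\beta\|_{H^1}+\|b_0\|_\infty\lesssim\|b\|$.

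We may assume that $\chi$ vanishes on the boundary or has mean zero. The same is true of $\psi$, because $\int b\cdot\nabla\chi=0$ when $\chi\in H^1_0$. The $b_0$ term is then bounded by Poincaré's inequality. For the other term, extend the $H^1_0$ function by zero and the other two by a Sobolev extension. This proves (2.3), and (2.4) follows.

For (2.5), assume by density that $u$ is smooth. The viscous part equals $\int\partial_ju_k\,\partial_kv\cdot\partial_jv$, which is bounded by $C\|\nabla u\|\|\nabla v\|\|v\|_{H^2}$. The pressure part is $\int u_k\,\partial_kv\cdot\nabla p$, to which (2.3) applies. Conclude with (S1). ∎

Write $\operatorname{osc}_\ell P=\sup\{|P(x)-P(y)|:x,y\in\Omega,\ |x-y|<\ell\}$.

**Lemma 2.2.** *Let $0\le\rho\le\rho^*$, $f\in H^1_0$, $G\in L^4$, and let $u\in V$ solve $-\Delta u+\nabla P=\rho f+G$. For $\ell\le\ell_0$,*

$$
\|\nabla u\|_\infty+\operatorname{osc}_\ell P\le C(\Omega,\rho^*)\big(\ell^{-1}\|\nabla u\|+\|\sqrt\rho f\|+\ell\|\nabla f\|+\ell^{1/2}\|G\|_4\big).
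$$

*Proof.* By (S1) and $W^{1,4/3}\subset L^4$, the Stokes solution with right side $G'$ satisfies

$$
\|\nabla v\|_\infty+\|p\|_\infty\lesssim[G']:=\|G'\|_{4/3}^{1/2}\|G'\|_4^{1/2}.
$$

Fix $x\in\Omega$, and let $Q$ be the disc of radius $8\ell$ about $x$. Extend $\rho,f,G$ by zero. Let $f_Q$ be the mean of $f$ on $Q$, and let $m=\int_Q\rho$. The Sobolev–Poincaré and Hölder inequalities give

$$
[\rho(f-f_Q)1_Q]\lesssim\ell\|\nabla f\|,\qquad [G1_Q]\lesssim\ell^{1/2}\|G\|_4,
$$

$$
[\rho f_Q1_Q]\lesssim m^{3/8+1/8}|f_Q|\lesssim\|\sqrt\rho f\|+\ell\|\nabla f\|.
$$

Let $(v,p)$ be the sum of the three corresponding Stokes solutions. Apply (S3) to $(u-v,P-p)$, using $\ell^{-1}\|\nabla v\|_{L^2(\Omega\cap Q)}\lesssim\|\nabla v\|_\infty$. ∎

The next lemma is used in both the existence and the uniqueness proof.

**Lemma 2.3 (divergence corrector).** *On a compact time interval, let $u\in L^\infty_t(V\cap H^2)\cap L^2_tW^{2,4}$ and $\xi\in L^\infty_tH^1_0$, with $\dot u,\dot\xi\in L^2_tH^1_0$. Put $f=-J(\xi,u)$. There is $Z\in L^2_tH^1_0\cap H^1_tL^2$ with $\operatorname{div}Z=f$ and*

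$$
\|\nabla Z\|\lesssim\|f\|,\qquad\|Z\|\lesssim\|\nabla\xi\|\|\nabla u\|,
$$

$$
\|D_tZ\|\lesssim\|\nabla\dot\xi\|\|\nabla u\|+\|\nabla\xi\|\|\nabla\dot u\|+\|\nabla u\|\|f\|.
$$

*The constants depend only on $\Omega$.*

*Proof.* The function $f$ has mean zero. Take $(Z,q)$ from (S2). Given $\varphi\in C_c^\infty(\Omega)^2$, let $(v,p)$ be the smooth Stokes solution with right side $\varphi$. Since $\int\nabla Z:\nabla v=0$,

$$
\int Z\cdot\varphi=-\int pf.\tag{2.6}
$$

With (2.4) and (S1), this bounds $\|Z\|$.

The flow of $u$ is bi-Lipschitz and has Jacobian one, so $J$ is invariant under passage to Lagrangian coordinates. Differentiating in those coordinates gives $D_tf=-J(\dot\xi,u)-J(\xi,\dot u)$. Hence (2.6) yields

$$
\frac d{dt}\int Z\cdot\varphi+\int(u\cdot\nabla Z)\cdot\varphi=\int p\big(J(\dot\xi,u)+J(\xi,\dot u)\big)+K,
$$

where $K=\int(u\cdot\nabla Z)\cdot(-\Delta v+\nabla p)-\int(\operatorname{div}Z)\,u\cdot\nabla p$. The first term on the right is bounded by (2.4). Using $\operatorname{div}v=0$, rewrite

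$$
\begin{aligned}
K={}&\int u_k(\partial_kZ_i\,\partial_ip-\partial_iZ_i\,\partial_kp)-\int u_k(\partial_kZ_i\,\partial_j\partial_jv_i-\partial_jZ_i\,\partial_k\partial_jv_i)\\
&-\int u_k(\partial_jZ_i-q\delta_{ij})\,\partial_j\partial_kv_i .
\end{aligned}
$$

The first two brackets are sums of Jacobians, and the rows of $\nabla Z-qI$ are divergence-free. So (2.3), with $\psi=u_k$, gives $|K|\lesssim\|\nabla u\|\|f\|\|\varphi\|$. The bound for $D_tZ$ follows by duality. Finally $Z_t=D_tZ-u\cdot\nabla Z\in L^2_tL^2$. ∎

## 3. Energy identities in the weak class

**Lemma 3.1.** *Let $u,w\in L^2(0,T;V)$ and $f\in L^2(0,T;V')$. Let $\rho\ge0$ be bounded and transported by $u$, with $\sqrt\rho\,w\in L^\infty_tL^2$. Suppose that for all $\varphi\in V$*

$$
\frac d{dt}\int\rho w\cdot\varphi=\int\rho w\cdot(u\cdot\nabla\varphi)+\langle f,\varphi\rangle,
$$

*with initial value $\int\sqrt{\rho_0}\,k\cdot\varphi$, where $k$ is in the $L^2$ closure of $\sqrt{\rho_0}V$. Then, outside a null set of times,*

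$$
\|\sqrt\rho\,w(t)\|^2=\|k\|^2+2\int_0^t\langle f,w\rangle,\qquad\text{and}\qquad\sqrt\rho\,w(t)\to k\text{ in }L^2\text{ as }t\to0 .
$$

*Proof.* Let $m\in W^{1,1}(0,T;V')$ represent $\varphi\mapsto\int\rho w\cdot\varphi$. Fix $\lambda>0$ and a field $z\in C^\infty([0,T]\times\overline\Omega)$ with values in $V$. Set

$$
Q(t,\varphi)=2\langle m(t),\varphi\rangle-\int\rho(t)|\varphi|^2-\lambda\|\nabla(\varphi-z(t))\|^2,\qquad e_\lambda(t)=\max_{\varphi\in V}Q(t,\varphi).
$$

Let $w_\lambda(t)$ be the maximizer and put $v=w_\lambda-z$. For a.e. $t$,

$$
Q(t,\varphi)=\|\sqrt\rho\,w\|^2-\|\sqrt\rho(w-\varphi)\|^2-\lambda\|\nabla(\varphi-z)\|^2 .
$$

Comparison with $\varphi=w$ and with $\varphi=z$ gives

$$
\|\sqrt\rho(w-w_\lambda)\|^2+\lambda\|\nabla v\|^2\le\lambda\|\nabla(w-z)\|^2,\qquad\|\sqrt\rho(w-w_\lambda)\|\le\|\sqrt\rho(w-z)\|.\tag{3.1}
$$

Thus $e_\lambda(t)\to\|\sqrt\rho\,w(t)\|^2$ for a.e. $t$ as $\lambda\to0$. Also $e_\lambda(0)\to\|k\|^2$, by the assumption on $k$.

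By (2.1), $|Q(t,\varphi)-Q(s,\varphi)|\le(1+\|\nabla\varphi\|^2)\int_s^t\kappa$ for some $\kappa\in L^1$. For fixed $\lambda$, the maximizer is bounded in $V$, so $e_\lambda$ is absolutely continuous. At Lebesgue points of $m'\in L^1_tV'$ and $\rho u\in L^2_tL^4$, the function $Q(\cdot,\varphi)$ is differentiable for every $\varphi$. Since $e_\lambda-Q(\cdot,w_\lambda(t))$ has a minimum at $t$, we get for a.e. $t$

$$
e_\lambda'=(\partial_tQ)(t,w_\lambda)=2\langle f,w_\lambda\rangle+2\int\rho(w-w_\lambda)\cdot(u\cdot\nabla w_\lambda)+2\lambda\int\nabla v:\nabla z_t .
$$

The last term tends to zero in $L^1(0,T)$ by (3.1). The Euler–Lagrange equation is $\rho(w-w_\lambda)=\lambda(-\Delta v+\nabla p)$. Writing $w_\lambda=v+z$ and using (2.5), we bound the middle term by

$$
C\|\nabla u\|\big(\|\nabla(w-z)\|+\|\nabla z\|_\infty\big)\|\rho(w-w_\lambda)\|.
$$

By (3.1), the last factor is uniformly bounded and tends to zero a.e. So this term also tends to zero in $L^1(0,T)$. Since $\|\nabla(w_\lambda-w)\|\le2\|\nabla(w-z)\|$, we conclude that

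$$
\Big|\|\sqrt\rho\,w(t)\|^2-\|k\|^2-2\int_0^t\langle f,w\rangle\Big|\le4\|f\|_{L^2V'}\|w-z\|_{L^2V}.
$$

Letting $z\to w$ proves the identity.

For $\varphi\in V$, expanding the square now gives $\|\sqrt\rho(w-\varphi)(t)\|\to\|k-\sqrt{\rho_0}\varphi\|$ as $t\to0$. This limit can be made arbitrarily small, and $\sqrt{\rho(t)}\varphi\to\sqrt{\rho_0}\varphi$ in $L^2$. Hence $\sqrt\rho\,w(t)\to k$. ∎

**Lemma 3.2.** *Let $u\in L^2_tV$, $a\in L^\infty_tH^1_0\cap L^2_tH^2$ and $D_ta\in L^2_tL^2$. Then $a\in C([0,T];H^1_0)$, the function $\|\nabla a\|^2$ is absolutely continuous, and for a.e. $t$*

$$
\frac12\frac d{dt}\|\nabla a\|^2=-\int D_ta\,\Delta a-\int\nabla u:\nabla a\otimes\nabla a=-\int a_t\Delta a .
$$

*Proof.* We have $a_t\in L^2_tL^{4/3}\subset L^2_tH^{-1}$, so $a$ is weakly continuous in $H^1_0$. Let $a_\lambda=(1-\lambda\Delta)^{-1}a$, with Dirichlet conditions. Then $\Delta a_\lambda\in L^\infty_tH^1_0$ and

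$$
\frac12\frac d{dt}\int\nabla a\cdot\nabla a_\lambda=-\int(D_ta-u\cdot\nabla a)\Delta a_\lambda .
$$

Since $a=a_\lambda-\lambda\Delta a_\lambda$ and $\int(u\cdot\nabla\Delta a_\lambda)\Delta a_\lambda=0$,

$$
\int(u\cdot\nabla a)\Delta a_\lambda=\int(u\cdot\nabla a_\lambda)\Delta a_\lambda=-\int\nabla u:\nabla a_\lambda\otimes\nabla a_\lambda .
$$

Integrate in time and let $\lambda\to0$, using $a_\lambda\to a$ in $L^2_tH^2\cap L^4_tW^{1,4}$. This gives the first equality. The second is an integration by parts at fixed time. Weak continuity and continuity of the norm give strong continuity. ∎

**Corollary 3.3.** *Every weak solution satisfies $A\in C([0,T];H^1)$. Outside a null set of times, (1.3) holds and $\sqrt\rho\,u(t)\to k_0$ as $t\to0$.*

*Proof.* Since $B\in L^4_{t,x}$, Lemma 3.1 applies with $w=u$ and $f=\Delta u+\operatorname{div}(B\otimes B)$. Lemma 3.2, with $a=A-A_*$, gives

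$$
\frac12\frac d{dt}\|B\|^2=-\int\sigma E^2-\int\nabla u:\nabla A\otimes\nabla A .
$$

The coupling terms cancel because $B\otimes B+\nabla A\otimes\nabla A=|B|^2I$. ∎

## 4. Existence of regular solutions

Define

$$
X=1+\|\nabla u\|^2+\|\sqrt\sigma E\|^2,\qquad Y=X^2+\|\sqrt\rho\,\dot u\|^2+\|\nabla E\|^2 .
$$

Call a weak solution *regular* if $\dot u,E\in L^2_{\rm loc}((0,T];H^1_0)$ and

$$
\operatorname*{ess\,sup}_{0<t<T}\,(tX+t^2Y)+\int_0^T\big(X+tY+t^2\|\nabla\dot u\|^2\big)\,dt\le C.\tag{4.1}
$$

By (2.1), a regular solution satisfies, for a.e. $t$,

$$
\rho\dot u=\operatorname{div}\Sigma,\qquad\Sigma=\nabla u-PI+B\otimes B.\tag{4.2}
$$

In this section, constants depend only on $\Omega$, $T$, and upper bounds for $\rho_0$, $\sigma_0$, $1/\sigma_0$ and the initial energy.

**Proposition 4.1.** *For data (1.2) there is a regular solution, with such a constant in (4.1). If $u_0\in V$ and $B_0\in H^1$, it can be chosen so that also*

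$$
\operatorname*{ess\,sup}_{0<t<T}\,(X+tY)+\int_0^T\big(Y+t\|\nabla\dot u\|^2+t^2\|\dot E\|_{H^1_0}^2+\|u\|_{W^{2,4}}\big)\,dt<\infty.\tag{4.3}
$$

### Step 1. Estimates at a fixed time

These estimates use only (2.2), (4.2), the energy bound, and $\dot u,E\in H^1_0$. Note that $1\le X\le Y^{1/2}$.

Elliptic regularity in (2.2) gives $\|B\|_{W^{1,r}}\lesssim1+\|E\|_r$ for $1<r<\infty$. Therefore

$$
\|B\|_4^4\lesssim X,\quad\|B\|_{W^{1,4}}^4\lesssim XY,\quad\|B\|_\infty\lesssim Y^{1/4},\quad\|B\cdot\nabla B\|\lesssim Y^{1/2},\quad\|B\cdot\nabla B\|_4\lesssim Y^{5/8}.\tag{4.4}
$$

By (S1) and the identity $D_t\nabla A=\nabla E-(\nabla u)^T\nabla A$,

$$
\|u\|_{H^2}+\|\nabla P\|+\|\dot B\|\lesssim Y^{1/2},\qquad\|\nabla u\|_4^4\lesssim XY,\qquad\big\||B||\nabla u|\big\|\lesssim X^{1/2}Y^{1/4}.\tag{4.5}
$$

Lemma 2.2 with $\ell=\ell_0Y^{-1/4}$ gives

$$
\|\nabla u\|_\infty\lesssim Y^{1/2}+Y^{-1/4}\|\nabla\dot u\|.\tag{4.6}
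$$

### Step 2. Local solutions for smooth data

In Steps 2–5 we treat $\sigma$ as an independent transported unknown. We assume that $\rho_0,\sigma_0$ are smooth and positive on $\overline\Omega$, that $u_0\in V\cap C_c^\infty$, and that $\Delta A_0\in C_c^\infty$.

We use the following classical linear result [LS, Da]. Let $r$ be positive and Lipschitz on $[0,\tau]\times\overline\Omega$, and let $v_0\in V\cap W^{5/3,6}$. Then the Dirichlet problem

$$
rv_t-\Delta v+\nabla p=G,\qquad\operatorname{div}v=0,\qquad v(0)=v_0
$$

has a unique solution in $W^{2,1}_6=L^6_tW^{2,6}\cap W^{1,6}_tL^6$. Its norm is at most $C(\|G\|_{L^6_{t,x}}+\|v_0\|_{W^{5/3,6}})$, where $C$ depends only on $\Omega$, $\min r$, the Lipschitz norm of $r$, and an upper bound for $\tau$. The same holds for scalar equations with bounded drift [LSU].

Let $\bar v\in C([0,\tau];V\cap C^1(\overline\Omega))$ have $C^1$ norm at most $\|u_0\|_{C^1}+1$. Transport $\rho$ and $\sigma$ by $\bar v$. Solve $\sigma(A_t+\bar v\cdot\nabla A)=\Delta A$, and then

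$$
\rho u_t-\Delta u+\nabla P=B\cdot\nabla B-\rho\,\bar v\cdot\nabla\bar v .
$$

For $\tau\le1$, the solution $u$ is uniformly bounded in $W^{2,1}_6$, so $u$ and $\nabla u$ are uniformly Hölder continuous. For small $\tau$, the map $\bar v\mapsto u$ is therefore a compact self-map. It is continuous by uniqueness for the linear problems, so Schauder's theorem gives a local solution. This construction needs only positive Lipschitz $\rho_0,\sigma_0$ and $u_0,A_0\in W^{5/3,6}$.

Let $[0,T^*)$ be a maximal interval of existence. Our smooth data satisfy the first compatibility condition for $A$. By scalar Schauder theory [LSU], $\nabla^2A$, and hence $X$, is continuous up to $t=0$.

On compact subintervals of $(0,T^*)$, apply the linear estimates to time difference quotients, first for $A$ and then for $u$. This gives $A_t,u_t\in W^{2,1}_6$ and $P_t\in L^6_tW^{1,6}$. Elliptic regularity then gives $A,u\in L^\infty_tW^{3,6}$.

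For a vector field $G$ we have

$$
D_t\operatorname{div}G=\operatorname{div}\big(D_tG-(\nabla u)G\big).\tag{4.7}
$$

Applying this to (2.2) gives

$$
\sigma\dot E=\operatorname{div}\Theta,\qquad\Theta=\nabla E-S\nabla A,\qquad S=\nabla u+(\nabla u)^T,\qquad E|_{\partial\Omega}=0.\tag{4.8}
$$

The $L^2$ estimate for time difference quotients in (4.8) shows that $E_t$, and hence $\dot E$, lies locally in $L^2_tH^1_0\cap H^1_tH^{-1}$. This regularity justifies the computations below, which are made for $t<\min(T,T^*)$.

### Step 3. The first estimate

The energy identity gives $\int X\,dt\le C$. Test (4.2) with $\dot u$, and use $\nabla\dot u=D_t\nabla u+(\nabla u)^2$:

$$
\begin{aligned}
&\frac d{dt}\Big(\frac12\|\nabla u\|^2+\int B\otimes B:\nabla u\Big)+\|\sqrt\rho\,\dot u\|^2\\
&\qquad=-\int(u\cdot\nabla u)\cdot(-\Delta u+\nabla P)+\int D_t(B\otimes B):\nabla u-\int B\otimes B:(\nabla u)^2 .
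\end{aligned}
$$

Testing (4.8) with $E$ gives

$$
\frac12\frac d{dt}\|\sqrt\sigma E\|^2+\|\nabla E\|^2=\int S\nabla A\cdot\nabla E .
$$

By (2.5) and (4.5), both right sides are $O(X^{1/2}Y^{3/4})$.

Since $\|B\|_4^2\lesssim1+\|\sqrt\sigma E\|$, the quantity

$$
\mathcal X=\|\nabla u\|^2+2\int B\otimes B:\nabla u+K\big(1+\|\sqrt\sigma E\|^2\big)
$$

is comparable to $X$ for a large constant $K$. Young's inequality gives

$$
\mathcal X'+Y\le CX^2.\tag{4.9}
$$

As $\int X\le C$, Gronwall's lemma applied to $t\mathcal X$ and to $\mathcal X$ yields

$$
\sup tX+\int tY\,dt\le C,\qquad\sup X+\int Y\,dt\le CX(0).\tag{4.10}
$$

### Step 4. The second estimate

By (4.7),

$$
\rho D_t\dot u=\operatorname{div}\big(\nabla\dot u-\dot PI+P(\nabla u)^T+R_0\big),
$$

where

$$
R_0=D_t(B\otimes B)-(\nabla u)^2-(\nabla u+B\otimes B)(\nabla u)^T .
$$

By (4.4) and (4.5), $\|R_0\|\lesssim Y^{3/4}$. For $\varphi\in V$, (2.3) gives

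$$
\Big|\int P\,\partial_iu\cdot\nabla\varphi_i\Big|\lesssim\|\nabla P\|\|\nabla u\|\|\nabla\varphi\|\lesssim Y^{3/4}\|\nabla\varphi\|.
$$

We have $\operatorname{div}\dot u=-J(u,u)$. Lemma 2.3 with $\xi=u$ provides $Z$ such that $\dot u-Z\in V$ and

$$
\|Z\|\lesssim X,\qquad\|\nabla Z\|\lesssim Y^{3/4},\qquad\|D_tZ\|\lesssim Y^{1/4}\big(\|\nabla\dot u\|+Y^{3/4}\big).
$$

Test the equation with $\dot u-Z$, which removes $\dot P$. Since $\|\sqrt\rho(\dot u-Z)\|\lesssim Y^{1/2}$,

$$
\frac12\frac d{dt}\|\sqrt\rho(\dot u-Z)\|^2+\|\nabla\dot u\|^2\le C\big(Y^{3/4}\|\nabla\dot u\|+Y^{3/2}\big).\tag{4.11}
$$

Next put $\Gamma=\nabla\dot E-D_t\Theta=(\nabla u)^T\nabla E+D_t(S\nabla A)$. By (4.4)–(4.6), $\|\Theta\|\lesssim Y^{1/2}$ and

$$
\|\Gamma\|+\|(\nabla u)\Theta\|\lesssim\|\nabla u\|_\infty Y^{1/2}+\|B\|_\infty\|\nabla\dot u\|\lesssim Y+Y^{1/4}\|\nabla\dot u\|.\tag{4.12}
$$

Testing (4.8) with $\dot E$ gives

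$$
\frac12\frac d{dt}\|\Theta\|^2+\|\sqrt\sigma\dot E\|^2=-\int\Theta\cdot\Gamma\le C\big(Y^{3/4}\|\nabla\dot u\|+Y^{3/2}\big).\tag{4.13}
$$

Set

$$
\mathcal Y=\|\sqrt\rho(\dot u-Z)\|^2+\|\Theta\|^2+\mathcal X^2 .
$$

This is comparable to $Y$, because $\|Z\|\lesssim X$ and $\|\Theta-\nabla E\|^2\lesssim XY^{1/2}$. From (4.9), (4.11) and (4.13),

$$
\mathcal Y'+c\big(\|\nabla\dot u\|^2+\|\dot E\|^2\big)\le CY^{3/2}.\tag{4.14}
$$

Thus $y=t^2\mathcal Y$ satisfies

$$
y'+ct^2\|\nabla\dot u\|^2\le C\,tY\,(1+y).
$$

Since $Y$ is integrable, there are times $s_k\to0$ with $s_kY(s_k)\to0$. Gronwall's lemma from $s_k$, together with the first bound in (4.10), proves (4.1).

Now $tY^{3/2}\le CY$ by (4.1). Multiplying (4.14) by $t$ therefore gives

$$
\sup tY+\int t\big(\|\nabla\dot u\|^2+\|\dot E\|^2\big)dt\le CX(0).\tag{4.15}
$$

Finally, (4.7) and (4.8) give $\sigma D_t\dot E=\operatorname{div}(\nabla\dot E-\Gamma-(\nabla u)\Theta)$. By (4.12),

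$$
\frac d{dt}\|\sqrt\sigma\dot E\|^2+\|\nabla\dot E\|^2\le C\big(Y^2+Y^{1/2}\|\nabla\dot u\|^2\big).
$$

Multiply by $t^2$. Integrate from times tending to zero along which $t^2\|\dot E\|^2\to0$; these exist by (4.15). Using $t^2Y\le C$, (4.10) and (4.15), we get

$$
\int t^2\|\nabla\dot E\|^2dt\le CX(0).\tag{4.16}
$$

### Step 5. Continuation

Suppose $T^*<\infty$, and take $T=T^*$. By (4.1) and (4.6), $u$ is bounded and $\nabla u\in L^1(0,T^*;L^\infty)$. So $\rho$ and $\sigma$ are Lipschitz up to $T^*$. Near $T^*$, $u$ is bounded in $H^2$ and $A$ is bounded in $W^{2,6}$. Hence $B\cdot\nabla B-\rho u\cdot\nabla u\in L^6_{t,x}$.

The linear theory gives $u,A\in W^{2,1}_6$ up to $T^*$. Their traces at $T^*$ lie in $W^{5/3,6}$, so the solution extends. This contradiction shows that $T^*=\infty$.

### Step 6. General data

Choose data as in Step 2 such that:

- $\rho_0^n\to\rho_0$ and $\sigma_0^n\to\sigma_0$ a.e., with $\rho_0^n$, $\sigma_0^n$, $1/\sigma_0^n$ uniformly bounded;
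- $A_0^n\to A_0$ in $H^1$, with the same boundary values;
- $\sqrt{\rho_0^n}\,u_0^n\to k_0$ in $L^2$.

For the last condition, first choose $u_0^n$ with $\sqrt{\rho_0}u_0^n\to k_0$, and then choose $\rho_0^n$. For $H^1$ data we also require $u_0^n\to u_0$ in $V$ and $A_0^n\to A_0$ in $H^2$.

On each interval $[\delta,T]$, the pair $(u^n,A^n)$ is bounded in $L^\infty_tH^2\cap H^1_tH^1$. A subsequence therefore converges in $C([\delta,T];H^1)$ for every $\delta>0$. By transport stability, $\rho^n$ and $\sigma^n$ converge in $C([0,T];L^p)$, and the limits satisfy $\sigma=1/\eta(\rho)$.

By the energy bound, the interval $(0,\delta)$ contributes $O(\sqrt\delta)$ to the integrated weak formulations, uniformly in $n$. So the limit is a weak solution with the given data. The material derivatives converge in distributions. Hence (4.1) passes to the limit by lower semicontinuity, and for $H^1$ data so do (4.10), (4.15) and (4.16).

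In the latter case, interpolating $L^4$ between $L^2$ and $L^8$ gives

$$
\|u\|_{W^{2,4}}\lesssim\|\rho\dot u\|_4+Y^{5/8}\lesssim t^{-1/3}\,Y^{1/6}\,\big(t\|\nabla\dot u\|^2\big)^{1/3}+Y^{5/8}.
$$

This is integrable by Hölder's inequality with exponents $2,6,3$. Proposition 4.1 is proved. ∎

## 5. Every weak solution is regular

**Proposition 5.1.** *If $u_0\in V$ and $B_0\in H^1$, every weak solution coincides with the solution satisfying (4.3).*

*Proof.* In this proof, the index $1$ denotes the weak solution and the index $2$ the solution satisfying (4.3). Dots on quantities with index $2$ refer to $u_2$. Put

$$
w=u_1-u_2,\qquad a=A_1-A_2,\qquad\delta\rho=\rho_1-\rho_2,\qquad\delta\sigma=\sigma_1-\sigma_2,
$$

$$
d(t)=\int_0^t\|\nabla w\|,\qquad N(t)=\int_0^t\|\nabla w\|^2,\qquad y=\|\sqrt{\rho_1}w\|^2+\|\nabla a\|^2+N .
$$

Then $y$ is bounded and $d^2\le tN$. Hardy's inequality gives $\int_0^td(s)^2s^{-2}ds\le4N(t)$. We write $\kappa$ for various functions in $L^1(0,T)$.

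*The transported quantities.* Fix $t$ and $\varphi,\psi\in H^1_0$. Let $\zeta(s)$ be transported by $u_2$, with $\zeta(t)=\varphi\psi$. Since $\nabla u_2\in L^1_tL^\infty$, we have $\|\nabla\zeta(s)\|_{4/3}\lesssim\|\nabla\varphi\|\|\nabla\psi\|$. By (2.1),

$$
\int\delta\rho(t)\,\varphi\psi=\int_0^t\!\!\int\rho_1w\cdot\nabla\zeta ,
$$

and likewise for $\delta\sigma$. Thus

$$
\Big|\int\delta\rho\,\varphi\psi\Big|+\Big|\int\delta\sigma\,\varphi\psi\Big|\lesssim d(t)\,\|\nabla\varphi\|\|\nabla\psi\|.\tag{5.1}
$$

*The velocity.* Apply (2.1) to $\int\rho_1u_2\cdot\varphi$ and subtract from the weak momentum equation. Then $w$ satisfies the equation of Lemma 3.1, with density $\rho_1$, drift $u_1$ and force $\Delta w+f$, where

$$
f=-\delta\rho\,\dot u_2-\rho_1w\cdot\nabla u_2+\operatorname{div}(B_1\otimes B_1-B_2\otimes B_2).
$$

The initial value is zero, because $u_2$ is bounded in $V$ and $\delta\rho(t)\to0$ in $L^2$. By (5.1) and (4.3),

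$$
\|f\|_{V'}^2\lesssim t\|\nabla\dot u_2\|^2N+\|\nabla u_2\|_4^2\|\sqrt{\rho_1}w\|^2+\big(\|B_2\|_\infty^2+\|\Delta a\|^2\big)\|\nabla a\|^2\le\kappa y .
$$

So $f\in L^2_tV'$, and Lemma 3.1 gives

$$
\|\sqrt{\rho_1}w(t)\|^2+N(t)\le\int_0^t\kappa y.\tag{5.2}
$$

*The magnetic field.* Let $G=a_t+u_1\cdot\nabla a=E_1-E_2-w\cdot\nabla A_2$. Since $B_2\in L^\infty_tH^1$, we have $\|w\cdot\nabla A_2\|\lesssim\|\nabla w\|$, and so $G\in L^2_tL^2$. Moreover,

$$
\Delta a=\sigma_1(G+w\cdot\nabla A_2)+\delta\sigma E_2 .
$$

Lemma 3.2, with $u_1=u_2+w$, gives

$$
\frac12\frac d{dt}\|\nabla a\|^2+\int\delta\sigma E_2G\le C\|\nabla w\|^2+C\big(\|\nabla u_2\|_\infty+\|\Delta a\|^2\big)\|\nabla a\|^2 .
$$

For $t>0$, apply (2.1) to $\sigma_1$ and to $\sigma_2$ with $\zeta=E_2a$:

$$
\frac d{dt}\int\delta\sigma E_2a=\int\delta\sigma E_2G+\int\delta\sigma\dot E_2a+\int\sigma_1a\,w\cdot\nabla E_2+\int\sigma_2E_2\,w\cdot\nabla a .
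$$

By (5.1) and (4.3), the last three terms are bounded by

$$
C\big(d\,\|\nabla\dot E_2\|+\|\nabla w\|\|\nabla E_2\|\big)\|\nabla a\|\le\frac{d^2}{t^2}+\|\nabla w\|^2+\kappa\|\nabla a\|^2 .
$$

Also $|\int\delta\sigma E_2a|\lesssim d\,\|\nabla E_2\|\|\nabla a\|\lesssim N^{1/2}\|\nabla a\|$, which tends to zero as $t\to0$. Integrating in time and using Young's inequality, we find

$$
\|\nabla a(t)\|^2\le CN(t)+\int_0^t\kappa y .
$$

With (5.2), this gives $y(t)\le\int_0^t\kappa y$. Hence $y=0$, and $\rho_1=\rho_2$ by uniqueness for the transport equation. ∎

**Corollary 5.2.** *Every weak solution with data (1.2) is regular.*

*Proof.* For a.e. $s$ we have $u(s)\in V$ and $B(s)\in H^1$, and the restriction to $[s,T]$ is a weak solution with data $(\rho,u,B)(s)$. By Propositions 5.1 and 4.1, it satisfies (4.1) on $(s,T)$ with $t-s$ in place of $t$. The constant is independent of $s$, because the energy is essentially bounded. Let $s\to0$. ∎

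## 6. Uniqueness from the initial time

Let $(\rho,u,B)$ and $(\tilde\rho,\tilde u,\tilde B)$ be weak solutions with the same data (1.2). Both are regular. Constants may now depend on their bounds (4.1).

Let $g$ be the sum, over the two solutions, of $X^{1/2}+(tY)^{1/2}+t\|\nabla\dot u\|$. Then $g\in L^2(0,T)$. Put $\ell=\ell_0\sqrt{t/T}$. By (4.1), (4.4), (4.5) and Lemma 2.2, each solution satisfies

$$
\begin{gathered}
\|\nabla u\|\le g,\qquad\|\nabla\dot u\|\le g/t,\qquad\|\nabla u\|+\|B\|_\infty\lesssim t^{-1/2},\\
\|\nabla u\|_\infty+\|\nabla P\|+\operatorname{osc}_\ell P+\|B\|_\infty^2\lesssim g\,t^{-1/2}.
\end{gathered}\tag{6.1}
$$

Away from $t=0$, both velocities lie in $L^\infty_tH^2\cap L^2_tW^{2,4}\cap H^1_tH^1$. For $s,t\in(0,T]$, their flows $\Psi_{t,s}$ and $\tilde\Psi_{t,s}$ from time $s$ to time $t$ are thus $C^1$ diffeomorphisms of $\overline\Omega$. They have Jacobian one and fix the boundary pointwise.

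### Step 1. The relative flow

For $0<s\le t$, let $\Phi^s_t=\tilde\Psi_{t,s}\circ\Psi_{s,t}$ and $M=\nabla\Phi_t^s-I$. With $D_t=\partial_t+u\cdot\nabla$, we have $D_t\Phi_t^s=\tilde u\circ\Phi_t^s$. Therefore

$$
D_tM=(\nabla\tilde u)\circ\Phi_t^s-\nabla u+\big((\nabla\tilde u)\circ\Phi_t^s\big)M-M\nabla u,\qquad M(s)=0 .
$$

By (6.1), $\frac d{dt}\|M\|\le Cg(1+\|M\|/\sqrt t)$. Young's inequality then gives

$$
\frac d{dt}\frac{\|M\|^2}{t}=\frac{2\|M\|}t\frac d{dt}\|M\|-\frac{\|M\|^2}{t^2}\le Cg^2\Big(1+\frac{\|M\|^2}t\Big).
$$

Hence $\|M(t)\|^2\le Ct\int_0^tg^2$, uniformly in $s$.

Choose $s_k\to0$ such that $\Phi_T^{s_k}$ converges weakly in $H^1$ and a.e. to a map $\Phi_T$. Then, for every $t\in(0,T]$,

$$
\Phi_t^{s_k}\to\Phi_t:=\tilde\Psi_{t,T}\circ\Phi_T\circ\Psi_{T,t}\qquad\text{a.e. and weakly in }H^1.\tag{6.2}
$$

Write $\Phi=\mathrm{id}+\xi$ and $h=\|\nabla\xi\|$. We have

$$
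\xi(t)\in H^1_0,\qquad h(t)^2\le Ct\int_0^tg^2.\tag{6.3}
$$

The limit preserves measure, in the sense that $\int f\circ\Phi_t=\int f$. Also $\det\nabla\Phi_t=1$, by distributional continuity of the Jacobian under weak $H^1$ convergence. We will not need $\Phi_t$ to be invertible or Lipschitz.

If measure-preserving maps converge in measure, then their compositions with a fixed $L^2$ function converge in $L^2$. This follows by approximating the function by continuous ones. Since

$$
\|\tilde\rho(t)\circ\Phi_t^s-\rho(t)\|=\|\tilde\rho(s)-\rho(s)\|\to0\qquad(s\to0),
$$

we obtain

$$
\tilde\rho\circ\Phi=\rho,\qquad\tilde\sigma\circ\Phi=\sigma.\tag{6.4}
$$

Define

$$
W=\tilde u\circ\Phi-u,\qquad\alpha=\tilde A\circ\Phi-A,\qquad\Pi=\tilde P\circ\Phi .
$$

For a.e. $t$, both $\tilde u$ and $\tilde A$ are in $C^1(\overline\Omega)$. So $W,\alpha\in L^2_{\rm loc}((0,T];H^1_0)$, and

$$
\begin{aligned}
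(\nabla\tilde u)\circ\Phi-\nabla u&=\nabla W-\big((\nabla\tilde u)\circ\Phi\big)\nabla\xi,\\
(\nabla\tilde A)\circ\Phi-\nabla A&=\nabla\alpha-(\nabla\xi)^T\big((\nabla\tilde A)\circ\Phi\big).
\end{aligned}\tag{6.5}
$$

By (6.2), $\Phi_t\circ\Psi_{t,T}=\tilde\Psi_{t,T}\circ\Phi_T$, and composition with $\Phi_T$ is a fixed isometry of $L^2$. Differentiating in Lagrangian coordinates gives

$$
D_t\xi=W,\qquad D_tW=(\tilde u_t+\tilde u\cdot\nabla\tilde u)\circ\Phi-\dot u,\qquad D_t\alpha=\tilde E\circ\Phi-E.\tag{6.6}
$$

By (6.3), $\Phi_t\to\mathrm{id}$ as $t\to0$. Corollary 3.3 and (6.4) then show that $\alpha$ and $\sqrt\rho\,W=(\sqrt{\tilde\rho}\,\tilde u)\circ\Phi-\sqrt\rho\,u$ tend to zero in $L^2$. Since $\|D_t\alpha\|\lesssim g$, we conclude that

$$
\|\sqrt\rho\,W\|^2+\frac{h^2}t+\frac{\|\alpha\|^2}t\to0\qquad(t\to0).\tag{6.7}
$$

### Step 2. The displacement and the flux function

From $D_t\nabla\xi=\nabla W-\nabla\xi\nabla u$ we get $h'\le\|\nabla W\|+Cgh/\sqrt t$. Hence

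$$
\frac d{dt}\frac{h^2}t+\frac{h^2}{2t^2}\le4\|\nabla W\|^2+Cg^2\frac{h^2}t.\tag{6.8}
$$

The columns of $\operatorname{adj}\nabla\Phi=I+\operatorname{adj}\nabla\xi$ are divergence-free, and $\det\nabla\Phi=1$. This gives the Piola identity

$$
\int\big((\operatorname{div}G)\circ\Phi\big)\,\psi=-\int\big((I+\operatorname{adj}\nabla\xi)(G\circ\Phi)\big)\cdot\nabla\psi\qquad(G\in W^{1,4},\ \psi\in H^1_0).\tag{6.9}
$$

For smooth $G$ it follows from the chain rule. The general case follows by density, since $W^{1,4}\subset C(\overline\Omega)$ and $\Phi$ preserves measure.

Take $G=\nabla\tilde A$ and $\psi=\alpha$. By (2.2) and (6.4)–(6.6),

$$
\frac12\frac d{dt}\|\sqrt\sigma\alpha\|^2+\|\nabla\alpha\|^2\le C\|\tilde B\|_\infty h\|\nabla\alpha\|.
$$

Using $\|\tilde B\|_\infty^2\lesssim g/\sqrt t$, we obtain

$$
\frac d{dt}\frac{\|\sqrt\sigma\alpha\|^2}t+\frac{\|\nabla\alpha\|^2}t\le C\,\frac ht\cdot\frac{gh}{\sqrt t}.\tag{6.10}
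$$

### Step 3. The velocity

Apply (6.9) to the rows of $\tilde\Sigma$ and subtract (4.2). By (6.4)–(6.6), for every $\varphi\in H^1_0(\Omega)^2$,

$$
\int\rho D_tW\cdot\varphi+\int\nabla W:\nabla\varphi=\int(\Pi-P)\operatorname{div}\varphi+\int\Pi J(\xi,\varphi)+\int R:\nabla\varphi.\tag{6.11}
$$

Here $R$ collects the viscous and magnetic errors. With $\beta=\|B\|_\infty+\|\tilde B\|_\infty$, (6.5) and (6.1) give

$$
\|R\|\lesssim\big(\|\nabla\tilde u\|_\infty+\beta^2\big)h+\beta\|\nabla\alpha\|\lesssim\frac{gh+\|\nabla\alpha\|}{\sqrt t}.\tag{6.12}
$$

The constraint $\operatorname{div}\tilde u=0$ becomes $\operatorname{tr}\big(\nabla(\tilde u\circ\Phi)\operatorname{adj}\nabla\Phi\big)=0$, that is,

$$
\operatorname{div}W=-J(\xi,u)-J(\xi,W).
$$

We correct only the first term. Lemma 2.3, with $\dot\xi=W$, gives $Z$ with $\operatorname{div}Z=-J(\xi,u)$. By (6.1),

$$
\|Z\|\lesssim\frac h{\sqrt t},\qquad\|\nabla Z\|\lesssim\frac{gh}{\sqrt t},\qquad\|D_tZ\|\lesssim g\Big(\|\nabla W\|+\frac ht\Big).\tag{6.13}
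$$

Take $\varphi=W-Z$ in (6.11). Then $\operatorname{div}\varphi=-J(\xi,W)$, so the two terms containing $\Pi J(\xi,W)$ cancel:

$$
\begin{aligned}
\frac12\frac d{dt}\|\sqrt\rho\,\varphi\|^2+\|\nabla W\|^2={}&\int\nabla W:\nabla Z-\int\rho D_tZ\cdot\varphi+\int R:\nabla\varphi\\
&+\int PJ(\xi,W)-\int\Pi J(\xi,Z).
\end{aligned}\tag{6.14}
$$

By (2.4) and (6.1),

$$
\Big|\int PJ(\xi,W)\Big|\lesssim\frac{gh}{\sqrt t}\|\nabla W\|.\tag{6.15}
$$

The function $\Pi$ need not lie in $H^1$, so we split it. Extend $\tilde P$ to $H^1(\mathbb R^2)$, and let $P^\flat$ be its mollification at scale $\ell$. Then

$$
\|\nabla P^\flat\|+\ell\|\nabla P^\flat\|_\infty\lesssim\|\nabla\tilde P\|.
$$

For $x\in\Omega$, the set $\Omega_\ell$ of (S3) has measure comparable to $\ell^2$. By Poincaré's inequality on the disc of radius $\ell$, the value $P^\flat(x)$ differs from the mean of $\tilde P$ over $\Omega_\ell$ by at most $C\|\nabla\tilde P\|$. Therefore

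$$
\|\tilde P-P^\flat\|_\infty\lesssim\operatorname{osc}_\ell\tilde P+\|\nabla\tilde P\|\lesssim g/\sqrt t .
$$

Since $\Phi$ preserves measure, and $h\lesssim\ell$ by (6.3),

$$
\|\nabla(P^\flat\circ\Phi)\|\le\|\nabla P^\flat\|+\|\nabla P^\flat\|_\infty h\lesssim g/\sqrt t .
$$

Use Hölder's inequality for $(\tilde P-P^\flat)\circ\Phi$ and (2.4) for $P^\flat\circ\Phi$. This gives

$$
\Big|\int\Pi J(\xi,Z)\Big|\lesssim\frac{gh}{\sqrt t}\|\nabla Z\|\lesssim g^2\frac{h^2}t.\tag{6.16}
$$

Insert (6.12), (6.13), (6.15) and (6.16) into (6.14). By Young's inequality, there is a constant $C_1$ such that

$$
\frac d{dt}\|\sqrt\rho\,\varphi\|^2+\|\nabla W\|^2\le\frac{h^2}{16t^2}+C_1\frac{\|\nabla\alpha\|^2}t+Cg^2\Big(\|\sqrt\rho\,\varphi\|^2+\frac{h^2}t\Big).\tag{6.17}
$$

### Step 4. Conclusion

Set

$$
y=\|\sqrt\rho\,(W-Z)\|^2+\frac{h^2}{4t}+C_1\frac{\|\sqrt\sigma\alpha\|^2}t .
$$

This function is locally absolutely continuous on $(0,T]$. Add (6.17), one quarter of (6.8), and $C_1$ times (6.10):

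$$
y'+\frac{h^2}{16t^2}\le Cg^2y+C\,\frac ht\cdot\frac{gh}{\sqrt t}.
$$

By Young's inequality, $y'\le Cg^2y$. By (6.7) and (6.13), $y(t)\to0$ as $t\to0$. Since $g^2\in L^1(0,T)$, Gronwall's lemma gives $y\equiv0$.

Thus $\xi=0$ and $\alpha=0$, and $W=D_t\xi=0$. So $\Phi=\mathrm{id}$, and with (6.4),

$$
(\tilde\rho,\tilde u,\tilde B)=(\rho,u,B)
$$

almost everywhere, including on the vacuum set. ∎

## 7. End of the proof of the Theorem

Part 1 follows from Proposition 4.1 and Section 6.

Part 2 follows from (4.1), (4.4), (4.5), (S1) and elliptic regularity in (2.2), using $u_t=\dot u-u\cdot\nabla u$ and $B_t=\nabla^\perp(E-u\cdot\nabla A)$.

By Part 2, $u\in C((0,\infty);H^1)$, so $\sqrt\rho\,u$ is continuous in $L^2$ for $t>0$. Corollary 3.3 then gives Part 3 for all times.

The bounds in Part 4 are contained in (4.3). Since $u\in L^1(0,T;W^{2,4})$, differentiating the flow equation twice shows that $\Psi_{0,t}$ is bounded in $W^{1,\infty}\cap W^{2,4}$. The formula $\rho(t)=\rho_0\circ\Psi_{0,t}$ and the embedding $H^2\subset W^{1,4}$ give the persistence of $W^{1,p}$ and $H^2$ regularity. ∎

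Every energy-class weak solution of the inhomogeneous Navier–Stokes equations is a weak solution of (1.1) with $B=0$. The Theorem therefore gives uniqueness, regularity and the energy equality for those equations in $\Omega$, whenever $0\le\rho_0\in L^\infty$ and $\sqrt{\rho_0}u_0\in L^2$.
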